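# Energy levels of critical elliptic equations in dimensions three and four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the energies of finite-energy solutions of $-\Delta u=|u|^{4/(n-2)}u$ on $\mathbb R^3$ and $\mathbb R^4$ form a closed discrete set, and that below any level the solutions form finitely many connected components. No assumption is made on sign, symmetry or non-degeneracy. The same holds for equations of Yamabe and Brezis–Nirenberg type on compact real-analytic manifolds of these dimensions, with or without boundary.

To this end we reduce the equation near an arbitrary bubble tree to a finite-dimensional equation with an expansion in the bubble scales and their logarithms, and prove a finiteness theorem for such equations.

## 1 Introduction

By the work of Simon [Si], an analytic energy with elliptic Euler–Lagrange equation is locally constant on its set of critical points. Its critical values are therefore discrete whenever the critical points of bounded energy form a compact set. In scale-invariant problems this compactness fails. A sequence of solutions can split into a tree of bubbles, and Simon's theory does not say whether the energies of such a sequence accumulate.

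In this paper we answer this question in dimensions $n=3,4$ for
$$-\Delta u=|u|^{2^*-2}u,\qquad u\in\dot H^1(\mathbb R^n),\qquad 2^*=\tfrac{2n}{n-2},\tag{1.1}$$
the Euler–Lagrange equation of $E(u)=\int\frac12|\nabla u|^2-\frac1{2^*}|u|^{2^*}$. Its solutions are the bubbles of Yamabe type problems [St] and the solitons of the energy-critical wave equation [DJKM].

All positive solutions have the same energy $E_1$ [CGS]. Ding [Di] found sign-changing solutions of arbitrarily large energy, and many further families are now known, see [DMPP, MW, LS, NP], but there is no classification. It follows from [Si, St] that an accumulation point of the energies must be a sum of at least two non-zero energies. Weth [We] removed the first candidate by showing that sign-changing solutions have energy at least $2E_1+\delta$. To our knowledge, discreteness of the whole set of energies was not known in any dimension.

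We allow $u$ to take values in $\mathbb R^d$, so that the stationary states of the critical Schrödinger equation are included.

**Theorem 1.1.** *Let $n\in\{3,4\}$ and $E_*<\infty$. The set of solutions $u\in\dot H^1(\mathbb R^n,\mathbb R^d)$ of (1.1) with $E(u)\le E_*$ has finitely many connected components, and $E$ is constant on each. In particular the set of energies of solutions is closed and discrete.*

As in [DKM, MW], a non-zero solution is called *non-degenerate* if all its Jacobi fields come from Möbius transformations and rotations of the target.

**Corollary 1.2.** *For $n\in\{3,4\}$ there are, up to these symmetries, only finitely many non-degenerate solutions of (1.1) below any energy level.*

Now let $(X,g)$ be a compact connected real-analytic Riemannian manifold with real-analytic, possibly empty, boundary. Let $V$ and $K>0$ be real-analytic up to the boundary, and consider
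$$-\Delta_gu+Vu=K|u|^{2^*-2}u,\qquad u\in H^1_0(X,\mathbb R^d),\tag{1.2}$$
with energy $E(u)=\int_X\frac12(|\nabla u|^2+V|u|^2)-\frac1{2^*}K|u|^{2^*}$. This includes the Yamabe equation and the Brezis–Nirenberg problem [BN]. Our main result is the following.

**Theorem 1.3.** *Let $\dim X\in\{3,4\}$ and $E_*<\infty$. The set of solutions of (1.2) with $E(u)\le E_*$ has finitely many connected components in $H^1_0$, and $E$ is constant on each.*

Thus the energies of a bubbling sequence of solutions, if they converge, are eventually constant. Moreover, bubbling forces the existence of a continuum of solutions. This gives a generic compactness result with no restriction on the energy level, in contrast to results near the lowest level such as [PV].

**Corollary 1.4.** *Let $d=1$, $\dim X\in\{3,4\}$, and let $\mathcal H$ be a separable Banach space of real-analytic functions, continuously and densely embedded in $C^0(X)$. For a residual set of $V\in\mathcal H$, equation (1.2) has only finitely many solutions below each energy level.*

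**Remark 1.5.** We use that the nonlinearity is a polynomial. For $n\ge5$ it is not analytic at $u=0$, and we prove nothing in these dimensions. Our proof gives no explicit bound on the number of components.

Our reduction to finite dimensions resembles the method of Malchiodi, Rupflin and Sharp [MRS]. They compare maps that undergo bubbling with a non-compact finite-dimensional family of adapted bubbles on the original domain, and obtain an energy gap from the expansion of the energy in the bubble scale. Rupflin [Ru] developed this method for harmonic maps. Jin, Xiong and Zhou [JXZ] prove Łojasiewicz–Simon inequalities for the Yamabe functional on domains near configurations built from the positive bubble. Waldron and Yin [WY] use a bubbling obstruction to obtain discreteness of low Yang–Mills energies.

In [MRS] the first term of the expansion has a sign, and this decides the question. For a tree of unknown and possibly degenerate bubbles, any number of terms may vanish. We construct a family that solves the equation exactly on the necks, and expand to all orders. The expansions contain logarithms of the scales and need not converge. However, they hold on complex domains so large that they determine the function, and this replaces the sign condition.

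This use of the Phragmén–Lindelöf principle is due to Ilyashenko [Il]. It was extended to several variables without logarithms in [KRS] and to general one-variable scales in [GKS]; see also Mourtada's work [Mo] on related algebras. We need several variables together with logarithms, and give a complete proof of the required statement. It borrows the use of non-singular systems of maximal rank from Khovanskii [Kh] and Wilkie [Wi], and elimination by Weierstrass division from Denef and van den Dries [DD]. The boundary value problem on the necks is that of Shilnikov [Sh], and the matching of necks and bodies is in the spirit of Mazzeo and Pacard [MP].

The paper is organised as follows. Section 2 contains the abstract finiteness theorem. In Section 3 we construct the adapted bubble trees and prove the main results, using a proposition on necks that is proved in Section 4. The bubbling analysis is recalled in the Appendix.

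## 2 An abstract result

For $R\ge1$ let
$$\Omega_R=\{T\in\mathbb C:\operatorname{Re}T>R+|\operatorname{Im}T|^{1/2}\}.$$
A *monomial* is either $1$ or $T^ae^{-bT}$ with integers $a\ge0$, $b\ge1$. Monomials other than $1$ are $O(e^{-\operatorname{Re}T/2})$ on $\Omega_R$.

**Definition 2.1.** Let $W$ be open in a complex Banach space. A bounded holomorphic map $f$ from $\Omega_R^l\times W$ to a Banach space is a *Dulac map* if for all $j\le l$ and $L>0$
$$f=\sum_{\mathfrak n}\mathfrak n(T_j)f_{\mathfrak n}+O(e^{-L\operatorname{Re}T_j})$$
uniformly. Here the sum runs over finitely many monomials, and the $f_{\mathfrak n}$ are Dulac maps of the remaining variables. For $l=0$ there is no condition.

A *box* $B\subset\mathbb C^N$ is a product of $\Omega_R^l$ and of discs with real centres. Its coordinates are $x=(T,\xi)$. We write $B'\Subset B$ if $R'>R$ and the closed discs of $B'$ lie in the discs of $B$. Let $\mathcal D(B)$ be the ring of holomorphic functions on $B$ that are real at real points and are Dulac maps on every $B'\Subset B$.

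**Theorem 2.2.** *Let $\Phi\in\mathcal D(B)$, and let $x_k$ be real zeros of $\Phi$ in a box $B'\Subset B$. Then infinitely many $x_k$ lie in one connected set of real zeros of $\Phi$.*

We first record the calculus of these maps.

**Lemma 2.3.** *(a) Sums and products of Dulac maps are Dulac maps, as are their derivatives on smaller domains. If $F(T,w,z)$ and $f(T,w)$ are Dulac maps, and $f$ takes values in a convex subset of the $z$-domain of $F$ at positive distance from its boundary, then $F(T,w,f)$ is a Dulac map.*

*(b) If $F(T,w,z)$ is a Dulac map for $\|z\|<2\delta$ with $\|F\|\le\delta$ and $\|D_zF\|\le\frac12$, then the solution of $z=F(T,w,z)$ is a Dulac map.*

*Proof.* Sums and products are clear, and derivatives are handled by Cauchy's estimate. For the rest we use induction on $l$. Fix $j$, and let a superscript $0$ denote the coefficient of the monomial $1$.

As $f-f^0=O(e^{-\operatorname{Re}T_j/2})$, we can expand $F(T,w,f)$ by inserting the expansions of $F$ and $f$ and applying Taylor's formula at $z=f^0$. The resulting coefficients are Dulac maps by induction.

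In (b), the fixed point $z^0$ of $F^0$ and the operator $A=(1-D_zF^0(z^0))^{-1}$ are Dulac maps by induction and (a). Also $z-z^0=O(e^{-\operatorname{Re}T_j/2})$. Suppose $\tilde z$ is a finite expansion with $\tilde z^0=z^0$ and $z-\tilde z=O(e^{-L\operatorname{Re}T_j})$. Then for large $\operatorname{Re}T_j$, the map $\tilde z+A(F(\tilde z)-\tilde z)$ differs from $z$ by $O(e^{-(L+1/2)\operatorname{Re}T_j})$. Expanding $F(\tilde z)$ as before, we gain half an order at each step. ∎

### 2.1 Hardy fields and wide domains

A *Hardy field* is a field of germs at $+\infty$ of real-analytic functions that is closed under differentiation. Its elements are eventually monotone, and any element tending to $+\infty$ can serve as the variable. Its real closure is again a Hardy field [Ro].

A *wide domain* is a set
$$\{|\tau|>r_0,\ |\arg\tau|<\tfrac\pi2-\omega(|\tau|)\},$$
where $\omega>0$ is continuous and non-increasing, with $\int^\infty\omega\,dr/r<\infty$. Each $\Omega_R$, and each intersection of two wide domains, contains a wide domain.

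Let $\tau\to+\infty$ be an element of a Hardy field $\mathcal L$. We call $\mathcal L$ *$\tau$-regular* if the following hold. Every $f\in\mathcal L$ extends holomorphically in $\tau$ to a wide domain. If $f\to0$ on the real axis, then $f\to0$ at infinity in some wide domain.

**Lemma 2.4.** *(a) A bounded holomorphic function on a wide domain vanishes if it is $O(e^{-L\tau})$ on the real axis for every $L$.*

*(b) The real closure of a $\tau$-regular field is $\tau$-regular.*

*(c) Let $\mathcal L$ be $\tau$-regular, and let $t,\varphi\in\mathcal L$ tend to $+\infty$, with $\tau=O(t)$ and $\varphi=O(t)$. Then $\mathcal L$ is $t$-regular. For every wide domain $D_0$, the function $\varphi$ maps some wide domain of the $t$-plane into $D_0$.*

*Proof.* (a) Extend $\omega$ by a constant to small $r$, and set
$$\Psi(z)=z+32\int_1^\infty\frac z{z+t}\,\omega(t/2)\,dt,\qquad\operatorname{Re}z>0.$$
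Then $\Psi(z)/z\to1$ at infinity. The real part of $z/(z+t)$ is positive, and is at least $\frac14$ for $t\le|z|$. So $\operatorname{Re}\Psi\ge2|\Psi|\,\omega(|\Psi|)$ for large $|z|$, and $\Psi$ maps a half-plane into the domain. The claim now follows from the Phragmén–Lindelöf theorem for a half-plane.

(b) Let $f$ be a root of an irreducible polynomial over $\mathcal L$. On some wide domain the coefficients extend, and the leading coefficient and the discriminant have no zeros. As the domain is simply connected, $f$ extends.

After division by a coefficient of maximal growth, the polynomial converges at infinity in a wide domain to a non-zero polynomial. So $f$ approaches a finite subset of the Riemann sphere. By connectedness it has a limit, which is its limit on the real axis.

(c) Put $\delta=t\,d/dt$. Choose a wide domain $D$ of the $\tau$-plane on which the finitely many elements used below extend and have the same limits as on the real axis. Starting from the real value of $\tau$ at which $t=r$, solve $d\tau/d\theta=i\,\delta\tau$ for $|\theta|<\pi/2$, as long as $\tau$ stays in $D$. Along the solution $df/d\theta=i\,\delta f$ for these elements, so $t=re^{i\theta}$.

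By l'Hôpital's rule, $\delta\tau/\tau$ and $\beta=\delta\varphi/\varphi$ have limits in $[0,1]$. Hence $|\tau|$ and $|\varphi|$ stay comparable to their initial values, and
$$\arg\varphi=\int_0^\theta\operatorname{Re}\beta .$$
If $\lim\beta<1$, then $\varphi$ stays in a sector of opening less than $\pi$, and so in $D_0$, for large $r$.

Otherwise $|\varphi|\ge r^{1/2}$. Put $g=\beta-1$ and suppose $g\ne0$. The limit of $\delta g/g$ is negative or zero.

- If it is negative, then $g^qt\to0$ for some integer $q\ge1$, so $|g|\le r^{-1/q}$ along the solution.
- If it is zero, then $g=g(r)(1+o(1))$ along the solution. Either $g(r)<0$, or $g(r)$ is positive and decreasing with $\int g\,dr/r=\log(\varphi/t)+\text{const}$ bounded.

In every case $|\arg\varphi|\le|\theta|+\omega_1(r)$, with $\omega_1$ as in the definition of a wide domain. If $D_0$ is defined by $\omega_0$, we conclude that $\varphi\in D_0$ for large $r$ and
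$$|\theta|<\tfrac\pi2-\omega_1(r)-2\omega_0(r^{1/2}).$$

Apply this first to $\varphi=\tau$ and $D_0=D$. It shows that the solution exists for such $\theta$. It thus defines a holomorphic inverse of $t(\tau)$ on a wide domain, with values in $D$ tending to infinity. Since $D$ can be taken inside any given wide domain, both claims follow. ∎

### 2.2 Points and curves

Fix a non-principal ultrafilter on $\mathbb N$. Limits in $k$ and the words "almost every $k$" refer to it, and ${}^*\mathbb R$ denotes the ultrapower. A *point* $x$ of $B$ is a sequence $(x_k)$ of real points of some $B'\Subset B$. Thus $f(x)\in{}^*\mathbb R$ for $f\in\mathcal D(B)$. The point is *constant* if almost all $x_k$ coincide.

A germ at $+\infty$ of a real-analytic curve $\gamma$ in the real part of some $B'\Subset B$ is *tame* if all $f\circ\gamma$, $f\in\mathcal D(B)$, lie in a Hardy field $\mathcal L$ with the following property:

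> If $\tau\in\mathcal L$ tends to $+\infty$ and all $T_j$ are $O(\tau)$ along $\gamma$, then $\mathcal L$ is $\tau$-regular, and each element of $\mathcal L$ is $O\big((\tau\prod_je^{T_j})^C\big)$ for some $C$.

Note that $T_j=T_je^{-T_j}/e^{-T_j}$ belongs to $\mathcal L$. We say that $x$ *lies on* $\gamma$ if $x_k=\gamma(t_k)$ for almost every $k$, with $t_k\to\infty$. In that case $f\circ\gamma$ is eventually positive, zero or negative according to the sign of $f(x)$.

Given $f_1,\dots,f_r\in\mathcal D(B)$ and an $r\times r$ minor $J$ of their Jacobian matrix, consider the complex manifold
$$M=\{f_1=\dots=f_r=0,\ J\ne0\}.$$
Bordering $J$ with the derivatives of a further function $f$ and with one further column defines vector fields $f\mapsto X_af$, $1\le a\le N-r$. They have coefficients in $\mathcal D(B)$ and annihilate the $f_i$. Up to sign, the $X_a/J$ are the coordinate fields on $M$ for the coordinates not involved in $J$.

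A *scale* at $x$ is a convex subring $\mathcal O\subset{}^*\mathbb R$ containing $1$ and all $e^{T_j(x)}$. Its maximal ideal $\mathfrak m$ defines the prime ideal
$$\mathfrak q=\{f\in\mathcal D(B):f(x)\in\mathfrak m\}.$$
A *frame* consists of $f_1,\dots,f_r\in\mathfrak q$ with a minor $J\notin\mathfrak q$, where $r$ is as large as possible. By maximality, $X_a\mathfrak q\subset\mathfrak q$.

We prove the following by induction on the number $l$ of variables $T_j$, for any number of discs.

**Proposition 2.5.** *$(A_l)$ If a frame vanishes at $x$, then each $f\in\mathfrak q$ vanishes on $M$ near $x_k$, for almost every $k$.*

*$(B_l)$ If $x$ is not constant, and $N-1$ functions in $\mathcal D(B)$ vanish at $x$ and have independent differentials there, then $x$ lies on a tame curve.*

We first show that $(B_l)$ allows us to connect points to tame curves. Let $M$ be defined by any $f_1,\dots,f_r$ and $J$, and let $B_0\Subset B_1\Subset B$. Suppose that one of the disc coordinates is called $\sigma$, and put $\tau=1/\sigma$. Let $y$ be a point of $B_0$ on $M$ with $\sigma(y)$ positive and infinitesimal.

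A *denominator* is a multiple $h\in\mathcal D(B)$ of $\sigma J\prod_je^{-T_j}$ with $|h|\le1$ on $B_1$ and $\log|h(y)|=o(\tau(y))$. Let $\mathcal V(h,\varepsilon)$ be the subset of $M\cap B_1$ on which
$$\operatorname{Re}\tau>1/\varepsilon,\qquad|\operatorname{Im}\tau|<\varepsilon(\operatorname{Re}\tau)^2,\qquad\min\{|h|,\operatorname{dist}(\cdot,\partial B_1)\}>e^{-\varepsilon\operatorname{Re}\tau}.$$
A tame curve in $M\cap B_0$ is *$h$-admissible* if along it $h\ne0$, $\tau\to+\infty$ and $T_j=o(\tau)$ for all $j$.

**Lemma 2.6.** *Let $h$ be a denominator.*

*(a) For every $\varepsilon>0$, an $h$-admissible curve extends, as a function of $\tau$, to a holomorphic map from a wide domain into $\mathcal V(h,\varepsilon)$.*

*(b) Assume $(B_l)$. Then there is an $h$-admissible curve $\gamma$ such that, for every $\varepsilon>0$ and almost every $k$, the point $y_k$ and the tail of $\gamma$ lie in the same component of the real part of $\mathcal V(h,\varepsilon)$.*

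*Proof.* (a) The disc coordinates and the bounded $T_j$ extend and converge to their real limits. By Lemma 2.4(c), the unbounded $T_j$ map a wide domain into the factor $\Omega_{R_0}$ of $B_0$. By the same lemma, for each $\delta>0$ we have $\operatorname{Re}(\delta\tau-T_j)>0$ on a wide domain.

For large $C$ the germ $h^{-1}(\tau\prod e^{T_j})^{-C}$ tends to zero, so it is bounded on a wide domain. Taking $\delta$ small and $\omega(r)\ge r^{-1/4}$ gives the required inequalities. The equations $f_i=0$ persist by the identity theorem.

(b) Let $M_0$ be the real part of $M\cap B_0\cap\{\sigma>0,\ h\ne0\}$. Let $\beta$ be the product of the functions $e^{-R_0}-e^{-T_j}$ and $\rho_i^2-(\xi_i-\xi_i^0)^2$ that define the real part of $B_0$. Set
$$H=h^2\beta e^{\lambda},$$
where $\lambda$ is a real linear combination of the $e^{-T_j}$ and the $\xi_i$. The sets $\{H\ge c\}$, $c>0$, are compact in $M_0$.

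The differentials of the $e^{-T_j}$ and $\xi_i$ span each cotangent space. By Sard's theorem we can therefore choose $\lambda$ so that the equations
$$\cos\theta\;X_aH=\sin\theta\;H\,X_a\sigma,\qquad1\le a\le N-r,\tag{2.1}$$
cut out a curve transversally in $M_0\times(-\frac\pi2,\frac\pi2)$.

Choose a regular value $\sigma_k'\in(\sigma(y_k),2\sigma(y_k))$ of $\sigma|_{M_0}$. Let $C_k$ be the component containing $y_k$ of
$$M_0\cap\{H>H(y_k)/2,\ \sigma\le\sigma_k'\}.$$
On $C_k$ we have $\tau\ge\tau(y_k)/2$ and $|h|\ge e^{-o(\tau(y_k))}$. So $C_k\subset\mathcal V(h,\varepsilon)$ for almost every $k$.

The maximum of $H$ on $C_k$ is attained at some $y_k'$, and this point satisfies (2.1) for some $\theta_k$. We regard $\theta$ as a further disc coordinate. By $(B_l)$, the non-constant point $(y',\theta)$ lies on a tame curve. Since $T_j(y')=o(\tau(y'))$, and since $T_j/\tau$ has a limit along the curve, its projection $\gamma$ is $h$-admissible. ∎

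We write $\mathcal U(h,\varepsilon)$ for the component of $\mathcal V(h,\varepsilon)$ that contains almost every $y_k$. Any two of these sets contain a third.

### 2.3 A Noetherian ring at a point

Let $x$ be a point of $B$. If $l\ge1$, assume $(A_{l-1})$ and $(B_{l-1})$. We construct rings $\mathcal R_0\subset\dots\subset\mathcal R_{\bar m}=\mathcal R$ of functions defined near almost every $x_k$.

*Case I: all $T_j(x)$ are finite.* Put $\bar m=N$, let $\zeta$ be the coordinates centred at $\lim x_k$, and let $\mathcal R_m$ be the ring of convergent real power series in $\zeta_1,\dots,\zeta_m$.

*Case II: the largest $T_j(x)$, say $T_1(x)$, is infinite.* Put $\tau=T_1$, $\sigma=1/\tau$ and $a_j=\lim T_j(x_k)/T_1(x_k)\in[0,1]$. For $j\ge2$ define
$$T_j'=T_j\quad\text{if }a_j=0,\qquad T_j'=\pm(T_j-a_j\tau)+c\quad\text{if }a_j>0,$$
where $c$ is a large constant and the sign makes $T_j'(x)\ge c$.

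Choose a box $\Subset B$ of which $x$ is still a point. Its half-plane type factors and its discs, together with a disc for $\sigma$, give a box $B'$ for the coordinates $(T_2',\dots,T_l',\sigma,\xi)$. In these coordinates $x$ becomes a point $z$ of $B'$ with $T_j'(z)=o(\tau(z))$. Write $\mathcal D'=\mathcal D(B')$.

The numbers bounded by $e^{\varepsilon\tau(z)}$ for every real $\varepsilon>0$ form a scale at $z$. Let $\mathfrak q'\subset\mathcal D'$ be its prime ideal. Choose a frame, with $\bar m$ functions, minor $J'$, manifold $M'$ and vector fields $X_a'$.

At $z$ the functions of the frame are exponentially small in $\tau$, while $|J'|\ge e^{-o(\tau)}$. Newton's method therefore gives a point $y$ on $M'$ that differs from $z$ only in the $\bar m$ coordinates involved in $J'$, and by at most $e^{-2b\tau}$ for some real $b>0$. The point $y$ has the same prime ideal and frame as $z$.

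We apply Lemma 2.6 to $M'$ and $y$. By $(A_{l-1})$ and connectedness,
$$\text{every element of }\mathfrak q'\text{ vanishes identically on each }\mathcal U(h,\varepsilon).\tag{2.2}$$
Every other element of $\mathcal D'$ divides a denominator. Since $M'$ contains an admissible curve, $\dim M'=N-\bar m\ge1$.

We parametrise a neighbourhood of $M'$ by
$$(\eta,\zeta)\mapsto\eta+e^{-b\tau(\eta)}\zeta,\qquad\eta\in M',\quad\zeta\in\mathbb C^{\bar m},\tag{2.3}$$
where $\zeta$ is added to the coordinates involved in $J'$. Then $x$ corresponds to $(y,\zeta(x))$ with $\zeta(x)$ infinitesimal. From now on $\tau=\tau(\eta)$. Put
$$\mathcal U_m(h,\varepsilon)=\{(\eta,\zeta_1,\dots,\zeta_m):\eta\in\mathcal U(h,\varepsilon),\ |\zeta_i|<e^{\varepsilon\operatorname{Re}\tau}\}.$$

Let $\mathcal R_m$ be the ring of germs, along these sets, of holomorphic functions $F$ that are real at real points and have the following property for some denominator $h$. The function $F$ is defined on some $\mathcal U_m(h,\varepsilon)$, and for every $L$ there are $\varepsilon_L>0$ and a finite sum such that
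$$\Big|F-\sum_{\nu\in\mathbb R}e^{-\nu\tau}P_\nu\Big|\le e^{-L\operatorname{Re}\tau}\quad\text{on }\mathcal U_m(h,\varepsilon_L),\qquad P_\nu\in\mathcal D'[1/h][\zeta].\tag{2.4}$$
Note that $h$ does not depend on $L$. Each $P_\nu$ is $O(e^{C\varepsilon\operatorname{Re}\tau})$ on $\mathcal U_m(h,\varepsilon)$, with $C$ independent of $\varepsilon$. We call $F$ *small* if $|F|\le e^{-\delta\operatorname{Re}\tau}$ on one of these sets, for some $\delta>0$.

**Lemma 2.7.** *(a) The coordinates $x_i$ and the elements of $\mathcal D(B)$ define elements of $\mathcal R$, and the $\partial/\partial x_i$ act on $\mathcal R$.*

*(b) In Case II, every non-zero $F\in\mathcal R_m$ has the form $e^{-\nu\tau}(P+g)$. Here $g$ is small, and $P\ne0$ is a polynomial in $\zeta$ whose non-zero coefficients are units of some $\mathcal D'[1/h]$.*

*(c) $\mathcal R_0$ is a field. Let $m\ge1$ and $0\ne F\in\mathcal R_m$. After a real linear change of $\zeta_1,\dots,\zeta_m$, the ideal $(F)$ contains a monic $W\in\mathcal R_{m-1}[\zeta_m]$ such that every element of $\mathcal R_m$ is congruent modulo $W$ to an element of $\mathcal R_{m-1}[\zeta_m]$. In particular $\mathcal R$ is Noetherian.*

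*Proof.* In Case I this is classical Weierstrass theory, so we consider Case II.

(a) On $\mathcal U_{\bar m}(h,\varepsilon)$ with $\varepsilon$ small we have $\operatorname{Re}T_j'\le2\varepsilon\operatorname{Re}\tau$ and $|\operatorname{Im}T_j'|\le(\operatorname{Re}T_j')^2$. So if $a_j>0$, then $\operatorname{Re}T_j\ge\frac12a_j\operatorname{Re}\tau$ and $|\operatorname{Im}T_j|\le C\varepsilon(\operatorname{Re}\tau)^2$. Hence the corresponding point $(T,\xi)$ lies in the box chosen above.

We expand $f\in\mathcal D(B)$ successively in all $T_j$ with $a_j>0$. In the primed coordinates, each resulting term is $e^{-\nu/\sigma}$ times an element of $\mathcal D'[1/h]$. Inserting (2.3) and using Taylor's formula at $\eta$ gives (2.4). The same argument applies to the $x_i$.

If $\varepsilon'\ll\varepsilon$, the flow of $X_a'$ for complex times of modulus at most $e^{-\varepsilon\operatorname{Re}\tau/2}$ maps $\mathcal U(h,\varepsilon')$ into $\mathcal U(h,\varepsilon)$. By Cauchy's estimate, $X_a'/J'$ and $\partial/\partial\zeta_i$ therefore preserve (2.4), with the same $h$. The Jacobian matrix of $x$ with respect to these derivations has entries in $\mathcal R$. Its determinant is the unit $\pm T_1^2e^{-\bar mb\tau}$. So the $\partial/\partial x_i$ act on $\mathcal R$.

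(b) By (2.2) we may discard from (2.4) all coefficients whose numerators lie in $\mathfrak q'$. If for some $L$ a term with $\nu<L-1$ remains, the smallest such $\nu$ gives the claim, after replacing $h$ by a multiple.

Otherwise $F$ is *flat*: for every $L$ we have $|F|\le e^{-L\operatorname{Re}\tau}$ on some $\mathcal U_m(h,\varepsilon)$. All derivatives of $F$ are then flat as well. Let $\gamma$ be the curve given by Lemma 2.6(b) for $h$. By Lemmas 2.6(a) and 2.4(a), each derivative of $F$ vanishes on the tail of $\gamma\times\{0\}$.

By analytic continuation along $\gamma$, all these derivatives vanish at one common point of the connected domain of $F$. Hence $F=0$.

(c) For $m=0$ we use (b) and the geometric series. For $m\ge1$, a linear change and multiplication by a unit reduce us to $F=P+g$, with $P$ monic of degree $p$ in $\zeta_m$ and $g$ small.

Let $\varepsilon'\ll\varepsilon$ and $\varrho=e^{\varepsilon\operatorname{Re}\tau}$. Over $\mathcal U_{m-1}(h,\varepsilon')$ all roots of $P$ lie in $|\zeta_m|<\varrho/2$. Cauchy's formula on $|\zeta_m|=\varrho$ writes any holomorphic $G$ as
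$$G=Q(G)P+R(G),\qquad\deg_{\zeta_m}R(G)<p,$$
where $Q$ and $R$ are bounded by a constant in the supremum norm of the disc $|\zeta_m|\le\varrho$. They do not depend on $\varrho$, and on polynomials they give Euclidean division. So they preserve (2.4), with the same $h$.

As $g$ is small, the Neumann series for the equation $\tilde Q=Q(G-g\tilde Q)$ converges. Its tails are eventually smaller than any given $e^{-L\operatorname{Re}\tau}$. Thus $\tilde Q\in\mathcal R_m$, and
$$G=\tilde QF+R(G-g\tilde Q).$$
For $G=\zeta_m^p$ this shows that $(F)$ contains a monic polynomial $W$ with $W-P$ small. The same division then applies to $W$.

Finally, $\mathcal R_m/(W)$ is finite over $\mathcal R_{m-1}$. By induction on $m$, the ring $\mathcal R_m$ is Noetherian. ∎

**Lemma 2.8.** *Let $\mathfrak p\subset\mathcal R$ be prime. After a real linear change of $\zeta$ there is $m_0$ such that $\mathfrak p\cap\mathcal R_{m_0}=0$, and $\mathfrak p$ contains a polynomial $W_m$ as in Lemma 2.7(c) for each $m>m_0$. The maximal ideal of $\mathcal R_{\mathfrak p}$ is generated by polynomials $P_m\in\mathcal R_{m-1}[\zeta_m]$, $m_0<m\le\bar m$, with $\partial P_m/\partial\zeta_m\notin\mathfrak p$.*

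*Proof.* We descend in $m$ as long as $\mathfrak p\cap\mathcal R_m\ne0$. Lemma 2.7(c) provides $W_m$, and shows that $\mathfrak p\cap\mathcal R_m$ is generated by polynomials in $\zeta_m$.

Among the polynomials in $\mathfrak p\cap\mathcal R_{m-1}[\zeta_m]$ whose leading coefficient is not in $\mathfrak p$, choose $P_m$ of least degree. Then $\partial P_m/\partial\zeta_m\notin\mathfrak p$. By Euclidean division, $P_m$ and $\mathfrak p\cap\mathcal R_{m-1}$ generate $\mathfrak p\cap\mathcal R_m$ after localisation. ∎

### 2.4 Proofs of the abstract results

*Proof of $(A_l)$.* Elements of $\mathcal R$ are finite at $x$ in Case I, and are $O(e^{CT_1})$ at $x$ in Case II. So they take values in $\mathcal O$, and $\mathfrak p=\{F:F(x)\in\mathfrak m\}$ is prime. Let $\mathfrak M$ be the maximal ideal of $\mathcal R_{\mathfrak p}$.

By Lemma 2.8, $\mathfrak M$ has generators whose differentials are independent modulo $\mathfrak M$. The frame $f_1,\dots,f_r$ also has independent differentials. We can therefore complete it to such a set of generators $f_1,\dots,f_r,Q_1,\dots,Q_s$. Suitable $\mathcal R_{\mathfrak p}$-linear combinations $Y_j$ of the $X_a$ then satisfy
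$$Y_jf_i=0,\qquad Y_jQ_i=\delta_{ij}.$$
They preserve the ideal $\mathfrak q\mathcal R_{\mathfrak p}\subset\mathfrak M$.

Let $I=(f_1,\dots,f_r)$ and $f\in\mathfrak q$. Suppose $f\in I+\mathfrak M^\nu$, and write $f\equiv\sum_{|\alpha|=\nu}c_\alpha Q^\alpha$ modulo $I$. Applying $Y^\alpha$ gives $\alpha!\,c_\alpha\in\mathfrak M$. Hence $f\in I+\mathfrak M^{\nu+1}$.

By Krull's intersection theorem, $f\in I$. Thus $Gf=\sum G_if_i$ with $G,G_i\in\mathcal R$ and $G(x)\ne0$. This identity holds near almost every $x_k$, which proves the claim. ∎

*Proof of $(B_l)$.* We apply Lemma 2.8 to $\mathfrak p=\{F:F(x)=0\}$. The differentials at $x$ of the elements of $\mathfrak p$ span a space of dimension $\bar m-m_0$. Hence $\bar m-m_0\ge N-1$. Moreover $\mathcal R/\mathfrak p$ is finite over $\mathcal R_{m_0}$.

In Case I we get $m_0\le1$, and $m_0=0$ would make $x$ constant. So each $\zeta_m(x)$ is a root of a monic polynomial with coefficients in $\mathcal R_1$. By Puiseux's theorem, $x$ lies on a curve given by convergent Puiseux series. Such a curve is tame.

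In Case II we have $\bar m\le N-1$, so $\dim M'=1$ and $m_0=0$. By $(B_{l-1})$, $y$ lies on a tame curve $\gamma'$, which is $h$-admissible for every denominator $h$. By Lemma 2.6(a), for each $h$ and $\varepsilon$ it maps a wide domain into $\mathcal U(h,\varepsilon)$.

Consider the field $\mathcal L_0=\{F\circ\gamma':F\in\mathcal R_0\}$. It is closed under $d/d\tau$, so it is a Hardy field. By Lemma 2.7(b), its non-zero elements have the form
$$c\,e^{-\nu\tau}(1+g),$$
where $g$ is small, $c$ lies in the Hardy field of $\gamma'$, and $\log|c|=o(\tau)$. Such an element tends to zero only if $\nu>0$, or if $\nu=0$ and $c\to0$. In both cases it tends to zero in a wide domain. So $\mathcal L_0$ is $\tau$-regular, and by Lemma 2.4(b) so is its real closure $\mathcal L$. All elements of $\mathcal L$ are $O(e^{C\tau})$.

Each $\zeta_m(x)$ is a root of a monic polynomial with coefficients in $\mathcal R_0$. It therefore agrees, for almost every $k$, with the value at $\tau(y_k)$ of some $\zeta_m(\cdot)\in\mathcal L$. This germ has a limit, which must be zero. Through (2.3), the pair $(\gamma',\zeta(\cdot))$ defines a curve $\gamma$ on which $x$ lies.

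We claim that $F\circ\gamma\in\mathcal L$ for all $F\in\mathcal R_m$, by induction on $m$. The germ $W_m\circ\gamma$ lies in $\mathcal L$ by induction. It vanishes at almost every $\tau(y_k)$, so it is zero. Division by $W_m$ now gives the claim.

In particular $\mathcal D(B)\circ\gamma\subset\mathcal L$. Since $T_1=\tau+o(1)$ along $\gamma$, Lemma 2.4(c) shows that $\gamma$ is tame. ∎

This completes the induction, and with it the proof of Proposition 2.5.

*Proof of Theorem 2.2.* Take $x=(x_k)$ and the scale $\mathcal O={}^*\mathbb R$. Then $\Phi\in\mathfrak q$, and any frame vanishes at $x$.

Adjoin a dummy disc coordinate $\sigma$. Choose $\sigma_k>0$ tending to zero so fast that a constant multiple of $\sigma J\prod e^{-T_j}$ is a denominator. By Lemma 2.6(b), almost all $x_k$ lie in one component of the real part of $M$. By $(A_l)$, $\Phi$ vanishes on an open subset of this component, and hence on all of it. ∎

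## 3 Proof of the main results

### 3.1 Definition of the adapted bubble trees

Consider a finite rooted tree with edges $e=1,\dots,l$. Each edge carries a fixed small radius $r_e$, a reference position $p_e^0$, and two parameters: a length $T_e\gg1$ and a position $p_e$ near $p_e^0$.

For an edge leaving the root, $p_e^0$ is a point of $X$. Around it we fix analytic coordinates with $g(p_e^0)=\mathrm{Id}$, in which $X$ is a ball or a half-ball $\{x_n\ge0\}$. These coordinates are used for all edges below $e$. Let $A(c)$ be the upper triangular matrix with positive diagonal for which $A(c)^{\mathsf T}g(c)A(c)=\mathrm{Id}$. It is analytic in $c$ and preserves the half-space.

To each edge, and to its lower vertex $v$, we assign the charts
$$\psi_e(x)=c_e+R_eA(c_e)x,\qquad\psi_v(y)=\psi_e(e^{-2T_e}y).$$
For an edge leaving the root, $c_e=p_e$ and $R_e=r_e$. For an edge $e'$ leaving $v$, we require $|p^0_{e'}|<\frac12$ and set
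$$c_{e'}=\psi_v(p_{e'}),\qquad R_{e'}=r_{e'}R_ee^{-2T_e}.$$

An edge is a *boundary edge* if its reference position lies on the boundary. Its position is then confined to the boundary, and its coordinates $x,y$ to the half-space. The balls $B_{10r_e}(p_e^0)$ of the edges leaving one vertex are required to be disjoint, to lie in $\{|y|<1\}$ unless the vertex is the root, and to avoid the boundary unless $e$ is a boundary edge.

The *neck* of $e$ is the region $e^{-2T_e}\le|x|\le1$. Through $x=e^{-2s}\theta$ we identify it with $[0,T_e]\times S$, where $S$ is $S^{n-1}$, or a closed hemisphere for a boundary edge. Its two *collars* are $\{s\le2\}$ and $\{s\ge T_e-2\}$.

The *body* of a vertex is obtained from $X$, for the root, or from $\{|y|\le e^4\}$, otherwise, by removing the sets $\psi_{e'}(\{|x|<e^{-4}\})$ of the edges leaving it. Bodies and necks cover $X$, and they overlap exactly in the collars.

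Put $\pi=(p_e,e^{-2T_e})_e$ and $\pi^0=(p_e^0,0)_e$. The affine map
$$\psi_v^{-1}\psi_{e'}(x)=p_{e'}+r_{e'}A(c_e)^{-1}A(c_{e'})x$$
is holomorphic in $\pi$, and equals $p_{e'}^0+r_{e'}x$ at $\pi^0$. We pull back the body by
$$y\mapsto y+\sum_{e'}\chi_{e'}(y)\Big(\psi_v^{-1}\psi_{e'}\big((y-p_{e'}^0)/r_{e'}\big)-y\Big),$$
where $\chi_{e'}$ equals $1$ on $B_{2r_{e'}}(p^0_{e'})$ and is supported in $B_{3r_{e'}}(p_{e'}^0)$. The root is treated in the same way. Each body thus becomes a fixed domain $X_v$ with fixed collars.

A function $u$ on $X$ is represented on $X_v$ by the pull-back $w_v$ of $(R_ee^{-2T_e})^{(n-2)/2}u\circ\psi_v$, or of $u$ itself at the root. On the neck it is represented by
$$\phi_e=(R_e|x|)^{(n-2)/2}\,u\circ\psi_e .$$
On a collar, $w_v$ and $\phi_e$ are related by a fixed change of variables and a fixed smooth positive factor, which we suppress.

Equation (1.2) becomes a semilinear elliptic equation
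$$\mathcal P_v(\pi,w_v)=0\quad\text{on }X_v .\tag{3.1}$$
Since $g$, $V$ and $K$ are analytic, its smooth coefficients depend holomorphically on $\pi$ near $\pi^0$. On a neck, (1.2) becomes
$$\phi_{ss}-\Lambda^2\phi+\mathcal N(\phi)=0,\qquad\Lambda=\big({-4}\Delta_S+(n-2)^2\big)^{1/2},\tag{3.2}$$
with Dirichlet conditions on $\partial S$. The eigenvalues of $\Lambda$ have the form $2j+n-2$, so they are *positive integers*. Taylor expansion of the coefficients at $x=0$, where the metric is Euclidean, gives
$$\mathcal N(\phi)=\sum_{j\ge1}e^{-2js}L_j\phi+\sum_{j\ge0}e^{-2js}K_j(\theta)\,(\phi\cdot\phi)^{2/(n-2)}\phi .\tag{3.3}$$
Here the $L_j$ are second order operators with $s$-independent coefficients. Both $L_j$ and $K_j$ are holomorphic in $\pi$.

There is a constant $C_0$, depending only on $\max K$, with the following property. For any $\varepsilon_1>0$, if the radii of the edges at the root are small and $\pi$ is near $\pi^0$, then
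$$|\text{coefficients of }L_j|\le\varepsilon_12^{-j},\qquad|K_j|\le C_02^{-j}.\tag{3.4}$$

The *boundary data* of $\phi\in H^2([0,T]\times S)$, vanishing on $\partial S$, are
$$\alpha=\tfrac12(\phi-\Lambda^{-1}\phi_s)(0),\qquad\beta=\tfrac12(\phi+\Lambda^{-1}\phi_s)(T).\tag{3.5}$$
They lie in $\mathcal T=\operatorname{Dom}\Lambda^{3/2}$, and are controlled by the $H^2$ norms of $\phi$ on $\{s\le1\}$ and $\{s\ge T-1\}$.

The next two results are proved in Section 4 and in the Appendix.

**Proposition 3.1.** *There are $\varepsilon_1>0$ and $R$, depending only on $C_0$, $n$ and $d$, such that the following holds under (3.4). For real $T>R$ and $\|\alpha\|_{\mathcal T},\|\beta\|_{\mathcal T}<\varepsilon_1$, problem (3.2), (3.5) has a solution $\phi\in H^2$ with these properties.*

*(a) It is real for real data, and depends continuously in $H^1$ on $(T,\alpha,\beta,\pi)$.*

*(b) Every solution with the same data and $\sup_s\|\Lambda\phi(s)\|_{L^2(S)}\le\varepsilon_1$ coincides with it.*

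*(c) The restrictions of $\phi$ and $\phi(T-\cdot)$ to $[0,3]\times S$ extend to Dulac maps of $T\in\Omega_R$ and of the complex parameters $(\alpha,\beta,\pi)$, with values in $H^2$.*

**Lemma 3.2.** *Let $u_k$ be solutions of (1.2) with bounded energy, and let $\varepsilon>0$. After passing to a subsequence, there is a tree as above, with radii less than $\varepsilon$, and there are parameters $T_{e,k}\to\infty$, $p_{e,k}\to p_e^0$, such that the $w_{v,k}$ converge smoothly on each $X_v$, and $\|\phi_{e,k}\|_{C^2}\le\varepsilon$ on each neck.*

### 3.2 Proof of Theorem 1.3

The energy is a polynomial on $H_0^1$. Solutions are smooth, so the second variation at a solution is Fredholm. By Simon's theorem [Si], $E$ is locally constant on the set of solutions. It therefore suffices to show the following: *of any sequence $u_k$ of solutions with bounded energy, infinitely many lie in one connected set of solutions.*

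We apply Lemma 3.2 with $\varepsilon\ll\varepsilon_1$. Our unknown is
$$Z=(w_v,\alpha_e,\beta_e)\in\prod_vH^2(X_v)\times\prod_e\mathcal T^2,$$
where the $w_v$ vanish on $\partial X$. Let $\phi_e$ be the solution given by Proposition 3.1, and define
$$\mathcal E(Z,T,p)=\Big(\mathcal P_v(\pi,w_v)\in L^2(X_v),\ \ (w_v-\phi_e)|_{\mathcal C}\in H^2(\mathcal C)\Big),$$
where $v$ runs over the vertices and $\mathcal C$ over the collars.

A real zero of $\mathcal E$ defines a solution of (1.2) on $X$, which depends continuously on $(Z,T,p)$ in $H^1_0$. Conversely, by Proposition 3.1(b), $u_k$ arises in this way from a zero $(Z_k,T_k,p_k)$. By Lemma 3.2 and (3.5), $Z_k$ converges to some $Z^0$.

The nonlinearity is a continuous polynomial from $H^2$ to $L^2$. By Proposition 3.1(c) and Lemma 2.3(a), $\mathcal E$ is therefore a Dulac map for large $R$ and complex $(Z,p)$ near $(Z^0,p^0)$. As all $\operatorname{Re}T_e\to\infty$, it converges uniformly to a holomorphic map $\mathcal E^0(Z,p)$ with $\mathcal E^0(Z^0,p^0)=0$. Put $\mathcal A=D_Z\mathcal E^0(Z^0,p^0)$.

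**Lemma 3.3.** *The operator $\mathcal A$ has finite-dimensional kernel and closed range.*

*Proof.* Let $\dot Z=(\dot w_v,\dot\alpha_e,\dot\beta_e)$. At each end of each neck, let $\dot\phi\in H^2([0,3]\times S)$ be the corresponding variation of the limit of the map in Proposition 3.1(c). At both ends we write $s$ for the distance from that end. Passing to the limit in (3.2) and (3.5), we see that $\dot\phi$ solves a homogeneous linear elliptic equation, and that $\dot\alpha_e,\dot\beta_e$ are given by (3.5) in terms of $\dot\phi$. Put
$$\Theta=\|\mathcal A\dot Z\|+\sum\|\dot w_v\|_{L^2(X_v)}+\sum\|\dot\phi\|_{L^2([0,3]\times S)} .$$

We use local elliptic estimates, which hold up to the Dirichlet boundary. For (3.1), they bound by $C\Theta$ the $H^2$ norm of $\dot w_v$ outside the halves $\{1<s\le2\}$ of the collars. For (3.2), they bound by $C\Theta$ the $H^2$ norm of $\dot\phi$ on $\{1\le s\le2\}$.

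The difference $\dot w_v-\dot\phi$ on a collar is a component of $\mathcal A\dot Z$. So both functions are bounded by $C\Theta$ in $H^2$ on the whole collar. With (3.5) we obtain $\|\dot Z\|\le C\Theta$. By Rellich's theorem, the $L^2$ terms in $\Theta$ are norms of compact operators applied to $\dot Z$. The lemma follows. ∎

Let $\Pi$ be the orthogonal projection onto the range of $\mathcal A$. Write $Z=Z^0+\kappa+Z'$ with $\kappa\in\ker\mathcal A$ and $Z'\perp\ker\mathcal A$. The equation $\Pi\mathcal E=0$ is equivalent to
$$Z'=Z'-\mathcal A^{-1}\Pi\,\mathcal E(Z^0+\kappa+Z',T,p).$$
The right-hand side satisfies the hypotheses of Lemma 2.3(b) if $\delta$ is small, $R$ is large and $(p,\kappa)$ is near $(p^0,0)$. We thus obtain a Dulac map $Z(T,p,\kappa)$ on a box $B$, which is real at real points. This is our finite-dimensional family of adapted bubble trees.

By uniqueness of the fixed point, $Z_k=Z(T_k,p_k,\kappa_k)$ for large $k$, with $\kappa_k\to0$. Extending the inner product complex-bilinearly, define
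$$\Phi(T,p,\kappa)=\langle\mathcal E,\mathcal E\rangle\big(Z(T,p,\kappa),T,p\big)\in\mathcal D(B).$$
The real zeros of $\Phi$ are zeros of $\mathcal E$, and they include the points $(T_k,p_k,\kappa_k)$. By Theorem 2.2, infinitely many of these points lie in one connected set of real zeros. Its image in $H_0^1$ is a connected set of solutions that contains infinitely many $u_k$. ∎

### 3.3 Proofs of Theorem 1.1 and of the corollaries

Stereographic projection identifies $\dot H^1(\mathbb R^n)$ with $H^1(S^n)$ and preserves the energy. It turns (1.1) into (1.2) with $V=n(n-2)/4$ and $K=1$. So Theorem 1.1 is a special case of Theorem 1.3.

*Proof of Corollary 1.2.* Near a non-degenerate solution $U$, the Lyapunov–Schmidt reduction places all solutions in a manifold of the same dimension as the orbit of $U$. So the orbit is open in the set of solutions. It is also closed, because a divergent sequence of Möbius transformations sends $U$ weakly to zero while preserving its norm. Each such orbit is thus a union of components, and Theorem 1.1 applies. ∎

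*Proof of Corollary 1.4.* The map $(u,V)\mapsto dE(u)$ is a submersion at each zero with $u\ne0$. Indeed, an element $\varphi$ of the cokernel solves the linearised equation and satisfies $u\varphi=0$. Both functions are analytic in the interior of $X$, so $\varphi=0$.

By the Sard–Smale theorem, for a residual set of $V$ the second variation is invertible at every non-zero solution. These solutions are therefore isolated. The zero solution is isolated too, because $E$ is locally constant on solutions and equals $\frac1n\int K|u|^{2^*}$ on them. So all components in Theorem 1.3 are points. ∎

## 4 Analysis of the equation on a neck

We approximate the solution by exponential polynomials and estimate these for complex $T$. The following lemma then produces the expansion. Let
$$\Omega^*=\{\operatorname{Re}T>9+|\operatorname{Im}T|^{1/3}\}\supset\Omega_{10}.$$

**Lemma 4.1.** *Let $f=\sum_{b\ge0}e^{-bT}P_b(T)$ be a finite sum, where $P_b$ is a polynomial of degree at most $2b$ with coefficients in a Banach space. Suppose that $\|f\|\le1$ on $\Omega^*$. For an integer $L\ge1$, let $f_{<L}$ be the sum over $b<L$. Then the coefficients of $f_{<L}$ are bounded by a constant $C_L$, and*
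$$\|f-f_{<L}\|\le C_L\exp\big(-L\operatorname{Re}T+2L|T|^{1/3}\big)\quad\text{on }\Omega^*.\tag{4.1}$$
*If a sequence of such sums converges for all real $T>9$, then it converges on $\Omega^*$, the coefficients converge, and the limit satisfies (4.1).*

*Proof.* Let $a$ be the largest norm of a coefficient of $f_{<L}$. The function
$$(f-f_{<L})\exp\big(L(T-2T^{1/3})\big)$$
tends to zero at infinity in $\Omega^*$. On $\partial\Omega^*$ we have $\operatorname{Re}(T-2T^{1/3})\le9$. The maximum principle therefore gives (4.1) with the constant $C(1+a)$, where $C$ depends only on $L$.

The functions $T^je^{-bT}$ with $j\le2b$ and $b<L$ span a finite-dimensional space that is invariant under translation. Hence
$$a\le CT_0^Ce^{(L-1)T_0}\max_{[T_0,T_0+1]}\|f_{<L}\|\qquad\text{for real }T_0\ge10.\tag{4.2}$$
Combining the two estimates gives
$$a\le CT_0^Ce^{(L-1)T_0}+C(1+a)\,T_0^C\,e^{-T_0+2L(T_0+1)^{1/3}} .$$
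For large $T_0$ we can absorb the last occurrence of $a$. This proves the first claim.

A sequence as in the statement converges locally uniformly on $\Omega^*$ by Vitali's theorem. We apply (4.1) and (4.2) to the difference of two of its terms. Letting first the indices and then $T_0$ tend to infinity shows that the coefficients form Cauchy sequences. ∎

*Proof of Proposition 3.1.* Problem (3.2), (3.5) is equivalent to $\phi=\Psi(\phi)$, where
$$\Psi(\phi)=e^{-\Lambda s}\alpha+e^{-\Lambda(T-s)}\beta+G\mathcal N(\phi),$$
$$Gf(s)=\frac1{2\Lambda}\Big(\int_0^se^{-\Lambda(s-r)}f(r)\,dr+\int_s^Te^{-\Lambda(r-s)}f(r)\,dr\Big).$$

**Step 1: estimates along a complex path.** Let $T\in\Omega^*$ and $\ell=\operatorname{Re}T$. We let $s$ run from $0$ to $T$ along the path $s(t)$, $t\in[0,\ell]$, with $\operatorname{Re}s(t)=t$, whose imaginary part is linear on the middle third and constant on the outer thirds. The integrals in $G$ are taken along this path.

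Put $\mu(t)=\min(t,\ell-t)$. Since $|\operatorname{Im}T|\le\ell^3$, and $\mu\ge\ell/3$ on the middle third, we have $|ds/dt|\le Ce^{\mu/4}$. Writing $|\cdot|$ for the norm of $L^2(S)$, set
$$\|\phi\|=\big\|e^{\mu/2}\big(|\Lambda^2\phi|+|\Lambda\phi_s|+|\phi_{ss}|\big)\big\|_{L^2(dt)}+\sup_te^{\mu/2}|\Lambda\phi|,\qquad\|f\|_*=\big\|e^{3\mu/4}|f|\big\|_{L^2(dt)}.$$

We have $\Lambda\ge1$, and $\mu$ is $1$-Lipschitz. So for each eigenvalue $\lambda$, convolution with $\lambda e^{-\lambda|t|}$ is bounded on $L^2$ with weight $e^{\mu/2}$, uniformly in $\lambda$ and $\ell$. Together with $(Gf)_{ss}=\Lambda^2Gf-f$, and the Cauchy–Schwarz inequality for the supremum, this gives
$$\|Gf\|\le C\|f\|_*,\qquad\|e^{-\Lambda s}\alpha\|+\|e^{-\Lambda(T-s)}\beta\|\le C(\|\alpha\|_{\mathcal T}+\|\beta\|_{\mathcal T}).$$

The linear terms in (3.3) carry a factor $|e^{-2s}|\le e^{-2\mu}$. For the nonlinear term we use $H^1(S^3)\subset L^6$ and $H^1(S^2)\subset L^{10}$. For $\|\phi\|,\|\tilde\phi\|\le\delta\le1$ we obtain
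$$\|\mathcal N(\phi)-\mathcal N(\tilde\phi)\|_*\le C(\varepsilon_1+\delta^2)\|\phi-\tilde\phi\|.$$
We fix $\delta$ small and then $\varepsilon_1\ll\delta$. Then $\Psi$ maps the ball $\|\phi\|\le\delta$ to itself and has Lipschitz constant at most $\frac12$ there. This holds uniformly in $T\in\Omega^*$ and in complex $(\alpha,\beta,\pi)$.

For real $T$ we let $\phi$ be the fixed point. The same estimates without weights show that there is at most one solution with given data and $\sup_s|\Lambda\phi|\le\delta$. This proves (b). The continuity in (a) follows from this uniqueness, the uniform $H^2$ bound and Rellich's theorem, after rescaling $[0,T]$ to a fixed interval.

**Step 2: approximation.** Let $\Pi_i$ be the projection onto the eigenspaces of $\Lambda$ with eigenvalue at most $i$. Define $\Psi_i$ by truncating the sums in (3.3) at $j=i$ and then composing $\Psi$ with $\Pi_i$. The estimates of Step 1 hold for $\Psi_i$, uniformly in $i$.

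Let $\phi_i$ be the $i$-th iterate of $\Psi_i$, starting from $0$. Then $\|\phi_i\|\le\delta$. For real $T$,
$$\|\phi_i-\phi\|\le2^{-i}\delta+2\|\Psi_i(\phi)-\Psi(\phi)\|\to0 .$$

**Step 3: the form of the approximations.** Put $s'=T-s$. We claim that every iterate of $\Psi_i$ is a finite sum of terms
$$e^{-as-bs'}Q(s,s')\,Y(\theta).\tag{4.3}$$
Here $Y$ is an eigenfunction, $a,b\ge0$ are integers, and $Q$ is a polynomial with
$$\deg Q\le a+b-1,\qquad\deg_sQ\le2a,\qquad\deg_{s'}Q\le2b .\tag{4.4}$$

This is true of the terms containing $\alpha$ and $\beta$. Each term of (3.3) either is a product of at least three factors $\phi$, or contains a factor $e^{-2js}$ with $j\ge1$. So the projected nonlinearity is a sum of terms (4.3) that satisfy (4.4) and also $\deg Q\le a+b-2$.

Consider the first integral in $G$ applied to such a term, and let $\lambda$ be the eigenvalue of $Y$.

- If $\lambda\ne a-b$, the integral equals $Y$ times
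$$e^{-as-bs'}\tilde Q(s,s')-e^{-(\lambda+b)s-bs'}\tilde Q(0,s+s'),$$
where the degrees of $\tilde Q$ do not exceed those of $Q$. The last polynomial has degree at most $2b\le(\lambda+b)+b-1$. So both terms satisfy (4.4).
- If $\lambda=a-b$, the integral equals $Y$ times
$$e^{-as-bs'}\int_0^sQ(r,s+s'-r)\,dr .$$
The degree in $s'$ does not increase. The total degree is at most $a+b-1$, which is at most $2a$ because $a>b$. So (4.4) holds again.

The second integral is treated by exchanging $s$ and $s'$. This proves the claim.

The functions (4.3) are entire, so the integrals do not depend on the path. The same formulae therefore describe $\phi_i$ for all $T\in\Omega^*$.

**Step 4: conclusion.** On $s\in[0,3]$, a term (4.3) is $e^{-bT}$ times a polynomial in $T$ of degree at most $2b$. On $s'\in[0,3]$ the same holds with $a$ in place of $b$. The path is horizontal on these intervals, so Step 2 bounds both restrictions of $\phi_i$ in $H^2$, uniformly for $T\in\Omega^*$.

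Lemma 4.1 now applies. The restrictions of $\phi$ extend to $\Omega^*$ and satisfy (4.1) for every $L$. On $\Omega_{10}$ we have $|T|\le C(\operatorname{Re}T)^2$, so the right-hand side of (4.1) is $O(e^{-L\operatorname{Re}T/2})$.

Finally, the extensions and their coefficients are bounded pointwise limits of holomorphic functions of $(\alpha,\beta,\pi)$. They are therefore holomorphic in these parameters. This proves (c). ∎

## Appendix A. Bubbling analysis

We prove Lemma 3.2 by the usual construction of a bubble tree, compare [Pa].

The measures $\mu_k=|u_k|^{2^*}dV_g$ have bounded mass. We use the standard small-energy regularity theorem, which holds up to the Dirichlet boundary. There is $\varepsilon_0>0$ such that, if $\rho$ is small and $\mu_k(B_{2\rho})\le\eta\le\varepsilon_0$, then
$$\rho^{(n-2)/2+j}|\nabla^ju_k|\le C_j\,\eta^{1/2^*}\quad\text{on }B_\rho .$$
So a subsequence converges smoothly away from finitely many points, at each of which the limit measure has an atom of mass at least $\varepsilon_0$. The same is true after rescaling. Fix $\eta\ll\varepsilon_0$, small in terms of $\varepsilon$.

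Suppose a vertex has been constructed, beginning with the root. We attach one edge $e$ for each concentration point $p_e^0$ in its coordinates. Let $m$ be the mass of the atom. Choose $r_e<\varepsilon$ so small that the conditions of Section 3.1 hold, and that the limit measure gives mass less than $\eta/4$ to $\overline B_{10r_e}(p_e^0)\setminus\{p_e^0\}$.

Consider the balls with centre in $\overline B_{r_e}(p_e^0)$, and with centre on the boundary if $p_e^0$ is a boundary point. Among these choose a ball $B_{\rho_k}(p_{e,k})$ of least radius with mass $m-\eta/2$. Then $\rho_k\to0$ and $p_{e,k}\to p_e^0$. For large $k$, the set $B_{10r_e}(p_e^0)\setminus B_{\rho_k}(p_{e,k})$ has mass less than $\eta$.

Define $T_{e,k}$ by $r_ee^{-2T_{e,k}}=100\rho_k$. The regularity theorem gives $\|\phi_{e,k}\|_{C^2}\le\varepsilon$ on the neck. It also shows that, in the coordinates of the new vertex, concentration can only occur in $|y|<\frac12$.

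By the minimality of $\rho_k$, each new atom has mass at most $m-\eta/2$. The only exception is an interior atom directly below a boundary edge, whose mass is at most $m$. All edges below an interior edge are interior, so the construction stops after finitely many steps. The bodies contain no concentration points, so the $w_{v,k}$ converge smoothly on them. ∎
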